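\documentclass[11pt,reqno]{amsart}
\usepackage[left=2.5cm,right=2.5cm,bottom=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem*{question}{Question}
\newtheorem{remark}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\M}{\mathbf{M}}
\newcommand{\ex}{\mathbf{e}}
\newcommand{\dif}{\mathrm{d}}
\newcommand{\p}{\partial}
\newcommand{\ddb}{\partial\bar\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\res}{\mathbin{\llcorner}}
\newcommand{\spt}{\operatorname{spt}}
\newcommand{\mult}{\operatorname{mult}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

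\title{Area-minimizing surfaces need not be locally calibrated}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In the sixties, L.~C.~Young found an area-minimizing surface whose double is not area-minimizing. This phenomenon appears to be global: a minimal surface is calibrated near each regular point, and by a theorem of F.~Morgan all two-dimensional area-minimizing cones are calibrated. We show that it nevertheless occurs in arbitrarily small neighborhoods of a singular point. To twelve points on a plane cubic we associate twelve smooth minimal disks through the origin of $\R^6$, and we prove that $k$ times their sum minimizes area near the origin exactly when $k$ is less than the order of the sum of the points in the group law. We also find an area-minimizing polynomial disk with one branch point whose double is not minimizing at any scale, and a family of multiple points for which the threshold for the existence of a local calibration is a Seshadri constant.
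\end{abstract}

\maketitle

\section{Introduction}\label{s: intro}

Calibrations are the basic tool for proving that a surface has least area. Recall that an integral current $T$ in $\R^N$ is \emph{area-minimizing} if no integral current with the same boundary has smaller mass $\M$, and that it is \emph{calibrated} if $T(\varphi)=\M(T)$ for a closed form $\varphi$ of comass at most one. We allow $\varphi$ to be only bounded and measurable, that is, a flat cochain as in \cite{Federer}. A calibrated current has least mass even among normal currents, whose multiplicities are real, so all its multiples $kT$ are area-minimizing.

Federer \cite{Federer} showed that in codimension one every area-minimizing current is calibrated. This fails in higher codimension: Young \cite{Young}, and later Morgan \cite{Morgan84} and White \cite{White84}, found curves in $\R^4$ whose multiples can be spanned more efficiently than the curves themselves. On the other hand, a small piece of a smooth minimal submanifold is always calibrated (see \cite{LawlorMorgan}), so at small scales the two notions can only differ at singular points. We say that $T$ is \emph{locally minimizing}, or \emph{locally calibrated}, if its restriction to some ball $B_R$ around the origin is area-minimizing, or calibrated.

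For the area of Lagrangian disks, the multiplicity is known to matter at a singular point. Gaia, Li and Orriols \cite{GLO} recently proved that the stable two-dimensional cones of Schoen and Wolfson \cite{SchoenWolfson} are minimizing among Lagrangian disks, although their multiple covers are unstable. They point out that this rules out a proof by calibration, and that they know of no cone with this behavior for the unconstrained area.

In dimension two there is no such cone. By Morgan's theorem \cite{Morgan82}, a two-dimensional area-minimizing cone is a sum of complex lines for an orthogonal complex structure on its span, and is therefore calibrated by a K\"ahler form. The analogy with complex curves goes further: interior singular points of area-minimizing surfaces are isolated, and near them the surface is a finite sum of branched disks \cite{Chang,DSS}, whose local structure was related to that of holomorphic curves by Micallef and White \cite{MicallefWhite}. This leads to the following question.

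\begin{question}
Is a two-dimensional area-minimizing current locally calibrated at its interior singular points? Are its multiples at least locally minimizing?
\end{question}

\subsection{Main results}
We show that both answers are negative, already for a union of smooth disks through a point of $\R^6=\CC^3$. For an integer $n\geq2$, consider the map
\begin{equation}\label{eq: Phi n}
\Phi_n(x_1,x_2,x_3)=\left(x_1+\overline{x_1^{n-1}x_2},\ x_2-\overline{x_1^n},\ x_3\right).
\end{equation}
It is a diffeomorphism near the origin, and it is harmonic and conformal on every complex line through the origin. Given a finite nonempty set $P\subset\PP^2$, let $C_P$ be the sum of the corresponding lines, and let $\Sigma_n(P)$ be its image under $\Phi_n$ near the origin. This is a sum of smooth embedded minimal disks which meet only at the origin, and its tangent cone is $C_P$.

\begin{thm}\label{thm: cubic}
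Let $E\subset\PP^2$ be a smooth cubic, with a flex as the origin of its group law. Let $P\subset E$ consist of twelve distinct points, and let $m\in\{1,2,\dots,\infty\}$ be the order of their sum. Then, for every integer $k\geq1$,
\[
k\,\Sigma_4(P)\ \text{ is locally minimizing}\quad\iff\quad k<m.
\]
Moreover, $\Sigma_4(P)$ is never locally calibrated.
\end{thm}

For $m=2$ we get an area-minimizing surface whose double is not minimizing in any ball around the singular point, as for the Schoen--Wolfson cones. For $m=\infty$ every multiple is locally minimizing, and still there is no local calibration. The first phenomenon also occurs for a single disk.

\begin{thm}\label{thm: disk}
The branched minimal disk $\Sigma\subset\CC^3$ parametrized near the origin by
\[
z\longmapsto\left(z^5+96\,\bar z^{17},\ z^6-85\,\bar z^{16},\ z^7\right)
\]
is locally minimizing, but $2\Sigma$ is not.
\end{thm}

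In particular, an area-minimizing surface in $\R^6$ with a true branch point need not be holomorphic for any orthogonal complex structure; compare the question recorded in \cite{WhiteLectures}.

Behind these examples there is an algebraic criterion. Let $\nu_k(P)$ be the supremum of the numbers $w>0$ for which some algebraic curve $Z\neq kC_P$ in $\CC^3$, counted with positive multiplicities, consists near infinity of $k$ sheets along each line of $C_P$, at distance $O(|x|^{1-w})$ from it. Recall also the \emph{Seshadri constant}
\[
\eps(P)=\inf_\Gamma\frac{\deg\Gamma}{\sum_{p\in P}\mult_p\Gamma},
\]
where $\Gamma$ ranges over the irreducible plane curves meeting $P$.

\begin{thm}\label{thm: seshadri}
Suppose that $x_1$ does not vanish on $P$ and that $x_2/x_1$ is injective on $P$. Then $\sup_k\nu_k(P)=1/\eps(P)$, and:
\begin{enumerate}[(i)]
\item $k\,\Sigma_n(P)$ is locally minimizing if $n>\nu_k(P)$, and it is not if $n<\nu_k(P)$;
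\item $\Sigma_n(P)$ is locally calibrated, by a continuous form, if $n>1/\eps(P)$, and it is not locally calibrated if $n<1/\eps(P)$.
\end{enumerate}
\end{thm}

The hypothesis on $P$ holds after a generic projective transformation.

\begin{remark}
Nagata's conjecture \cite{Nagata} states that $\eps(P)=1/\sqrt l$ for a set $P$ of $l\geq10$ very general points; the inequality $\leq$ always holds. Let $P_j$ be the preimage of $P$ under $[x]\mapsto[x_1^j:x_2^j:x_3^j]$, moved by a generic projective transformation. Then $\eps(P_j)=\eps(P)/j$, because a divisor is nef if and only if its pullback by a finite surjective map is nef. By Theorem~\ref{thm: seshadri}, the conjecture is thus equivalent to the statement that $\Sigma_n(P_j)$ is locally calibrated whenever $n>j\sqrt l$. Classifying the locally calibrated multiple points of minimal surfaces in $\R^6$ is therefore at least as hard as this problem.
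\end{remark}

Our examples need three complex dimensions, and we do not treat surfaces in $\R^4$ or $\R^5$. Nor do we settle the problem, left open in \cite{GLO}, of whether the Schoen--Wolfson cones are minimizing among surfaces of higher genus.

\subsection{Previous work}
In closed manifolds, Liu \cite{Liu} constructed open sets of metrics for which the minimizers in a given homology class of higher codimension admit no calibration. As in \cite{Young,Morgan84,White84}, the obstruction is global. Zhang \cite{Zhang} exhibited area-minimizing cones which admit no continuous calibration; those cones are calibrated by forms singular at the vertex, so their multiples are minimizing. For complete surfaces, Edelen, Franco Reyna and Minter \cite{EFM} proved that entire area-minimizing surfaces of density two are planar or quadratic.

Several ingredients of our proofs are adapted from earlier work. Comparing a singular surface with nearby holomorphic curves is the way in which necessary conditions for minimality are obtained in \cite{Morgan82,MicallefWhite}. Our sufficient condition is in the spirit of the theorem of Hardt and Simon \cite{HardtSimon} on hypersurfaces with a strictly stable and strictly minimizing tangent cone. Here the tangent cones have neither property, and we recover a substitute in a different metric. We also use the mean value inequality of Michael and Simon \cite{MichaelSimon} and Demailly's description of Seshadri constants by plurisubharmonic functions \cite{Demailly}. For the analogous role of Nagata's conjecture in symplectic packing, see \cite{McDuffPolterovich}.

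\subsection{Structure of the proof}
All our surfaces have the form $\Phi(C)$, where $C$ is a weighted homogeneous holomorphic curve and $\Phi(x)=x+\overline{G(x)}$ with $G$ holomorphic. On any holomorphic curve the Dirichlet energy of $\Phi$ is determined by the boundary, and its area is strictly smaller unless $\Phi$ is conformal on the curve. A holomorphic curve asymptotic to $kC$, shrunk towards the origin, therefore yields a better competitor, provided that it approaches $C$ fast enough to be cut off cheaply. We prove this in Section~\ref{s: identity}, where we also construct the calibrations of Theorem~\ref{thm: seshadri}.

The main point is the converse, Theorem~\ref{thm: criterion}: if no holomorphic curve approaches $kC$ fast, then no integral current does better than $k\Phi(C)$. In Section~\ref{s: reduction} we deduce our results from it by intersection theory on curves. In Section~\ref{s: cone metrics} we reduce it to the minimality of $kC$ for small perturbations of a K\"ahler cone metric. This is proved in Section~\ref{s: blowup} by a blowup argument, which uses integrality through the fact that $k$ complex numbers vanish if their first $k$ power sums do. Standard facts about currents and varifolds can be found in \cite{Simon}.

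\subsection{Statement on AI usage}
This article, including its proofs, was produced by an AI system. It has not been refereed or formally verified.

\section{An area identity and holomorphic competitors}\label{s: identity}

We write $\Lambda$ and $c$ for positive constants which may change from line to line. A hermitian form $H$ on $\CC^3$ is regarded as a quadratic function, and $\omega_H$ is the real $(1,1)$-form with $\omega_H(X,iX)=H(X)$. It is closed when $H$ is a complex Hessian $\ddb\phi$. To a pair of vectors $X,Y\in\CC^3$ we always associate
\[
U=\tfrac12(X-iY),\qquad W=\tfrac12(X+iY),
\]
so that $X=U+W$ and $Y=i(U-W)$. For every hermitian form $H$ and every $(2,0)$-form $\Xi$,
\begin{equation}\label{eq: algebra}
\begin{gathered}
\tfrac12\big(H(X)+H(Y)\big)=H(U)+H(W),\qquad \omega_H(X,Y)=H(U)-H(W),\\
\Xi(X,Y)=-2i\,\Xi(U,W).
\end{gathered}
\end{equation}

Fix integers $1\leq a_1\leq a_2\leq a_3$, and let $\CC^*$ act on $M=\CC^3\setminus\{0\}$ by $\lambda\cdot x=(\lambda^{a_j}x_j)_j$, with generator $V=(a_jx_j)_j$. Homogeneity and degrees refer to this action. Define $\rho:M\to(0,\infty)$ by $\sum_j|x_j|^2\rho^{-2a_j}=1$, so that $\rho(\lambda\cdot x)=|\lambda|\rho(x)$, and set
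\[
\gamma=\ddb\log\rho^2.
\]
This form is invariant. Since $\p\log\rho^2(V)=1$, its kernel contains $V$, and on the complex tangent spaces of the unit sphere $\{\rho=1\}$ it is a positive multiple of the Levi form. Hence $\gamma\geq0$, with kernel exactly $\CC V$.

Let $C$ be a finite sum of distinct orbits on which the action is free. On each of them choose a point $v$ and a complex $2$-plane transverse to $V(v)$, with linear coordinates $\zeta=(\zeta_1,\zeta_2)$. As the action is proper, for small $\zeta_0$ the maps
\[
(z,\zeta)\longmapsto z\cdot(v+\zeta),\qquad z\in\CC^*,\quad|\zeta|<\zeta_0,
\]
are biholomorphisms onto disjoint open sets, which we call the \emph{tubes}. Fix an invariant function $d\geq0$ on $M$, with $d^2$ smooth, which equals $|\zeta|$ near $C$ and is positive off $C$.

A \emph{holomorphic cycle} $Z$ is a locally finite sum of closed analytic curves in $\CC^3$ with positive integer multiplicities. We say that it is \emph{asymptotic to $kC$ with rate $w>0$} if, outside a compact set, it lies in the tubes and satisfies $|\zeta|=O(|z|^{-w})$, and in each tube the coordinate $z$ has degree $k$ on $Z$ near infinity. The symmetric functions of the values of $\zeta$ then extend holomorphically to $z=\infty$. Thus for large $|z|$ there is no branching, and $Z$ is locally a sum of $k$ holomorphic graphs. A homogeneous polynomial $F$ which vanishes to order $l$ along $C$ is $O(\rho^{\deg F-lw})$ on $Z$, so by the maximum principle
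\begin{equation}\label{eq: max principle}
\deg F<lw\quad\Longrightarrow\quad F\equiv0\ \text{ on }Z.
\end{equation}
We let $\nu_k(C)$ be the supremum of the rates of the cycles $Z\neq kC$, or zero if there are none. For the weights $(1,1,1)$ such cycles are algebraic, by the theorems of Remmert--Stein and Chow, so $\nu_k(C_P)=\nu_k(P)$.

Now fix a homogeneous polynomial $h(x_1,x_2)$ of degree $b>0$, and set
\[
G=\left(-\frac{a_2}{b+a_2}\,hx_2,\ \frac{a_1}{b+a_1}\,hx_1,\ 0\right),\qquad\Phi(x)=x+\overline{G(x)}.
\]
We work near the origin, where $\Phi$ is a diffeomorphism, and let $\Sigma=\Phi_\#C$. The map \eqref{eq: Phi n} corresponds to the weights $(1,1,1)$ and $h=-nx_1^{n-1}$. The disk of Theorem~\ref{thm: disk} corresponds to the weights $(5,6,7)$, the orbit of $v=(1,1,1)$ and $h=-272\,x_1x_2$.

By Euler's formula, the $1$-forms
\[
\theta_1=\dif G_1+h\,\dif x_2,\qquad\theta_2=\dif G_2-h\,\dif x_1
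\]
annihilate $V$. They have degrees $b+a_2$ and $b+a_1$, so $|\theta_j|^2\leq\Lambda\rho^{2(b+a_1)}\gamma$ for $\rho\leq1$. The pullback of the Euclidean metric by $\Phi$ is
\[
\hat g=H_G+2\Re Q,\qquad H_G=|\dif x|^2+|\dif G|^2,\qquad Q=\sum_j\dif x_j\,\dif G_j=\dif x_1\,\theta_1+\dif x_2\,\theta_2,
\]
where the products are symmetric. Since $Q(V)=0$, the map $\Phi$ is conformal and harmonic on each orbit, and $\Sigma$ is minimal. For the map \eqref{eq: Phi n},
\begin{equation}\label{eq: Q n}
Q=-(n-1)\,x_1^n\,\dif x_1\,\dif(x_2/x_1).
\end{equation}

\begin{lem}\label{lem: identity}
There is a smooth closed $2$-form $\Psi$ such that, for every $\hat g$-orthonormal pair $(X,Y)$ at a point of $M$ near the origin,
\begin{align}
1-\Psi(X,Y)&=2H_G(W)+4\Re\big[W_1\theta_1(U)+W_2\theta_2(U)\big]\label{eq: identity}\\
&\geq|W|^2-\Lambda\rho^{2(b+a_1)}\gamma(U).\label{eq: lower bound}
\end{align}
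If $(X,Y)$ is a positive basis of a complex line with Euclidean unit vector $X_0$, then
\begin{equation}\label{eq: gain}
1-\Psi(X,Y)\leq-c\,|Q(X_0)|^2.
\end{equation}
\end{lem}

\begin{proof}
The holomorphic form $\Xi=\sum_j\dif x_j\wedge\dif G_j+2h\,\dif x_1\wedge\dif x_2$ is closed, because $h$ does not depend on $x_3$. Let $\Psi=\omega_{H_G}+\Re(i\Xi)$. By \eqref{eq: algebra},
\begin{align*}
1=\tfrac12\big(\hat g(X)+\hat g(Y)\big)&=H_G(U)+H_G(W)+2\Re\sum_j\big[U_j\,\dif G_j(W)+W_j\,\dif G_j(U)\big],\\
\Psi(X,Y)&=H_G(U)-H_G(W)+2\Re\sum_j\big[U_j\,\dif G_j(W)-W_j\,\dif G_j(U)\big]\\
&\qquad+4\Re\big[h\,(U_1W_2-U_2W_1)\big].
\end{align*}
Subtracting gives \eqref{eq: identity}, and \eqref{eq: lower bound} follows from Young's inequality. Finally, $\Psi(X_0,iX_0)=H_G(X_0)$, while the $\hat g$-area spanned by $X_0$ and $iX_0$ is $(H_G(X_0)^2-4|Q(X_0)|^2)^{1/2}$. This gives \eqref{eq: gain}.
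\end{proof}

On the oriented tangent planes of $C$ we have $W=0$ and $\theta_j(U)=0$. By \eqref{eq: identity}, $1-\Psi$ vanishes to second order there. The gain in \eqref{eq: gain} is measured by
\[
\mathcal Q_R(Z)=\int_{Z\cap\{\rho<R\}}|Q(X_0)|^2,
\]
where $X_0$ is a unit tangent vector and we use the Euclidean area with multiplicity.

\begin{lem}\label{lem: competitor}
Let $Z$ be asymptotic to $kC$ with rate $w$, and suppose that
\begin{equation}\label{eq: large gain}
\lim_{\lambda\searrow0}\lambda^{-2w}\mathcal Q_R(\lambda\cdot Z)=\infty\qquad\text{for every }R>0.
\end{equation}
Then $k\Sigma$ is not locally minimizing. Condition \eqref{eq: large gain} holds if $w>b+a_2$ and $Q$ does not vanish identically on the tangent lines of $Z$.
\end{lem}

\begin{proof}
Fix a small $R>0$. For small $\lambda$, the part of $\lambda\cdot Z$ over $\{|z|\geq R\}$ in each tube is locally a sum of $k$ holomorphic graphs. By the Cauchy estimates, they are $O(\lambda^w)$ in $C^1$ on $\{R\leq|z|\leq2R\}$. Multiply them by a cutoff function of $|z|$ which equals one near $R$ and vanishes beyond $2R$, and leave the rest of $\lambda\cdot Z$ unchanged. The result is a cycle $T$ which agrees with $kC$ outside $\{\rho\leq\Lambda R\}$.

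Since $\Psi$ is closed and restricts to the area form of $C$, the $\hat g$-mass of $T$ exceeds that of $kC$ by at most the integral of $1-\Psi$ over the sheets of $T$. On the modified sheets the integrand is $O(\lambda^{2w})$. By \eqref{eq: gain}, the holomorphic part contributes at most $-c\,\mathcal Q_{cR}(\lambda\cdot Z)$. The total is negative for small $\lambda$, and $R$ was arbitrarily small.

For the last assertion, let $x(y)$ parametrize a compact disk in $Z$ on which $Q(x')\not\equiv0$. As $Q$ has degree $b+a_1+a_2$ and $|\lambda\cdot x'|\leq\lambda^{a_1}|x'|$, for small $\lambda$ we have
\[
\mathcal Q_R(\lambda\cdot Z)\geq\int\frac{\lambda^{2(b+a_1+a_2)}|Q(x')|^2}{|\lambda\cdot x'|^2}\geq c\,\lambda^{2(b+a_2)}.\qedhere
\]
\end{proof}

When enough polynomials vanish along $C$, the negative term in \eqref{eq: lower bound} can instead be absorbed by a closed form.

\begin{lem}\label{lem: calibration}
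For every $P$ and $k$ we have $\nu_k(P)\leq1/\eps(P)$. If $n>1/\eps(P)$, then $\Sigma_n(P)$ is locally calibrated by a continuous form.
\end{lem}

\begin{proof}
Let $w_0>1/\eps(P)\geq1$ be rational. On the blowup of $\PP^2$ at $P$, the class of $w_0$ times a line minus the exceptional divisor is ample \cite[Chapter~5]{Lazarsfeld}, so a multiple of it has no base points. Hence there are $l\geq1$ and forms $F_\alpha$ of degree $lw_0$ such that $\sum|F_\alpha|^2$ is comparable to $|x|^{2lw_0}d^{2l}$. By \eqref{eq: max principle}, a cycle with rate $w>w_0$ is supported on $C_P$ and so equals $kC_P$. This proves the first assertion.

Suppose now that $w_0<w_1<w_2<n$, and let $\psi=\frac1l\log\sum|F_\alpha|^2$. For $j=1,2$, replace $\frac{w_j}{w_0}\psi$ in each tube by its regularized maximum with $\log(|z|^{2w_j}|\zeta|^2)-K$. For large $K$ the first function dominates near the edge of the tube, and the second one dominates near $C_P$ because $w_j>w_0$. The exponential $\phi_j$ of the resulting function is smooth on $M$, positive off $C_P$ and homogeneous of degree $2w_j$, and $\log\phi_j$ is plurisubharmonic. In a conical neighborhood of $C_P$,
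\[
\ddb\phi_j=e^{-K}|z|^{2w_j}\left|\dif\zeta+w_j\,\zeta\,\frac{\dif z}{z}\right|^2.
\]
Since $w_1\neq w_2$ and $\gamma\leq\Lambda|\dif\zeta|^2$, there we have $\ddb(\phi_1+\phi_2)\geq c|x|^{2w_2}\gamma$ for $|x|\leq1$. Outside this neighborhood the same bound holds for $\phi_3=|x|^{2(w_2-w_1)}\phi_1$, because $\ddb\phi_3\geq\phi_3\,\ddb\log\phi_3\geq(w_2-w_1)\phi_3\gamma$. Thus $H=\ddb(\phi_1+\phi_2+\phi_3)$ vanishes on the tangent lines of $C_P$ and satisfies
\[
c\,|x|^{2w_2}\gamma\leq H\leq\Lambda|x|^{2w_1-2}|\dif x|^2\qquad\text{for }|x|\leq1.
\]
The form $\Psi-\omega_H$ is continuous and closed. By \eqref{eq: algebra} and \eqref{eq: lower bound}, near the origin
\[
1-(\Psi-\omega_H)(X,Y)\geq|W|^2-H(W)+H(U)-\Lambda|x|^{2n}\gamma(U)\geq0
\]
for all $\hat g$-orthonormal pairs, with equality on the tangent planes of $C_P$. So it calibrates $C_P$ for $\hat g$.
\end{proof}

\section{Reduction to the rigidity of holomorphic curves at infinity}\label{s: reduction}

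For a fixed multiplicity, much less is needed than in Lemma~\ref{lem: calibration}. We keep the notation of Section~\ref{s: identity}.

\begin{thm}\label{thm: criterion}
If $b+a_1>\max\{\nu_k(C),a_3\}$, then $k\Sigma$ is locally minimizing.
\end{thm}

We postpone the proof to the last two sections, and first derive the results of the introduction.

\begin{proof}[Proof of Theorem~\ref{thm: cubic} assuming Theorem~\ref{thm: criterion}]
Let $\hat E\subset\CC^3$ be the cone over $E$ and $L$ the divisor cut on $E$ by a line. Then $m$ is the order of the class $P-4L$ in $\operatorname{Pic}^0(E)$.

Suppose first that $k<m$. By Theorem~\ref{thm: criterion} it is enough to show that $\nu_k(P)\leq4-\frac1k$. Assume that $Z\neq kC_P$ is asymptotic to $kC_P$ with rate $w>4-\frac1k$. As $w>3$, \eqref{eq: max principle} gives $Z\subset\hat E$. Some irreducible component of $Z$ is not a line of $C_P$, and by its asymptotics it is no other line through the origin. Let $S$ be the normalization of its projective closure. The projection $\pi:S\to E$ has some degree $N\geq1$.

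The position vector is a meromorphic section of $\pi^*\mathcal O(-1)$. Its poles are the ends $q_\alpha$ of the component, and their orders $k_\alpha$ add up to at most $k$ over each point of $P$. If $O$ denotes its divisor of zeros, then
\begin{equation}\label{eq: divisor}
\sum_\alpha k_\alpha q_\alpha-O\sim\pi^*L,\qquad\text{so}\qquad\sum_\alpha k_\alpha=3N+\deg O.
\end{equation}
Let $\mu_\alpha$ be the local degree of $\pi$ at $q_\alpha$. In a local parameter $y$ at $q_\alpha$, $|z|$ is comparable to $|y|^{-k_\alpha}$ and $|\zeta|$ to $|y|^{\mu_\alpha}$. Hence $\mu_\alpha\geq wk_\alpha>4k_\alpha-1$, that is, $\mu_\alpha\geq4k_\alpha$. As all ends lie over the twelve points of $P$,
\[
12N\geq\sum_\alpha\mu_\alpha\geq4\sum_\alpha k_\alpha=12N+4\deg O.
\]
So equality holds throughout: $O=0$, and over every point of $P$ the $k_\alpha$ add up to the same integer $j=N/4$, with $1\leq j\leq k$. Pushing \eqref{eq: divisor} forward by $\pi$ gives $jP\sim4jL$. This contradicts $k<m$.

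We turn to the negative statements. The line bundle of $4L-P$ has degree zero, so it is flat and unitary, with a holonomy group of order $m$. Therefore there is a multivalued holomorphic function $s$ on $\hat E\setminus\{0\}$, homogeneous of degree four and with divisor $C_P$, whose branches differ by factors in this group. Let $\mathcal G\subset\mathbb S^1$ be the closure of the group, and define locally
\[
Z=\int_{\mathcal G}[\![\,s=\beta\,]\!]\,\dif\beta,
\]
using the Haar probability measure. This does not depend on the branch, and it defines a closed current in $\CC^3$ supported away from the origin. In each tube, for large $|z|$, every leaf $\{s=\beta\}$ is a graph with $|\zeta|=O(|z|^{-4})$. If $m<\infty$, then $mZ$ is a holomorphic cycle asymptotic to $mC_P$ with rate four.

At most three points of $E$ lie on $\{x_1=0\}$, and $x_2/x_1$ has at most six critical points on $E$. So there is $p\in P$ at which $x_1\neq0$ and $\xi=x_2/x_1-(x_2/x_1)(p)$ is a local coordinate on $E$. Near the corresponding line, $s=x_1^4\,\xi\,u(\xi)$ with $u(0)\neq0$. For a large constant $K$, the leaf $\{s=\lambda^4\beta\}$ of $\lambda\cdot Z$ is a graph of bounded slope over $\{|x_1|\geq K\lambda\}$, on which $|\dif\xi/\dif x_1|\geq c\lambda^4|x_1|^{-5}$. By \eqref{eq: Q n}, $|Q(X_0)|\geq c\lambda^4/|x_1|$ there, and so
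\[
\mathcal Q_R(\lambda\cdot Z)\geq c\,\lambda^8\log\frac{cR}{K\lambda}.
\]
This is \eqref{eq: large gain} with $w=4$. If $m<\infty$, Lemma~\ref{lem: competitor} shows that $m\Sigma_4(P)$ is not locally minimizing. Adding copies of $\Sigma_4(P)$ to the competitor, the same holds for every $k\geq m$.

Finally, the proof of Lemma~\ref{lem: competitor} modifies and estimates one sheet at a time, with bounds uniform in $\beta$, so it applies to the average $Z$ also when $m=\infty$. It produces, in any ball around the origin, a normal current with the same boundary as $\Sigma_4(P)$ and smaller mass. Hence there is no local calibration.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm: disk} assuming Theorem~\ref{thm: criterion}]
Here $b+a_1=16$ and $b+a_2=17$. We take the transverse plane $\{x_1=0\}$, so that in the tube
\[
x=\big(z^5,\ z^6(1+\zeta_1),\ z^7(1+\zeta_2)\big).
\]
For the minimality it suffices to prove that $\nu_1(C)\leq15$. Let $Z$ be asymptotic to $C$ with rate $w>15$. By \eqref{eq: max principle}, the polynomial $x_1x_3-x_2^2$, which has degree $12$, vanishes on $Z$. The map $x_1:Z\to\CC$ is proper of degree five. Consider the entire function
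\[
F(z)=\prod_{y\in Z,\ x_1(y)=z^5}\big(z^6-x_2(y)\big)=\sum_{l=0}^5c_l(z^5)\,z^{6(5-l)},
\]
where $\pm c_l$ is the $l$-th elementary symmetric function of the values of $x_2$ on a fiber. Since $|x_2|^2=|x_1||x_3|\leq\Lambda|x_1|$ on $Z\cap\{|x_1|\leq1\}$, the function $c_l$ vanishes at zero to order at least $\lceil l/2\rceil$. The six terms of the sum thus vanish to orders at least $30,29,23,22,16,15$. At infinity, one factor of $F$ is $O(|z|^{6-w})$ and the others are $O(|z|^6)$, so $F=o(|z|^{15})$. Therefore $F\equiv0$. As $x_3=x_2^2/x_1$ on $Z$, this means that $Z$ contains $C$. The holomorphic cycle $Z-C$ is then compact, hence zero.

Next let $Z$ be the image of the curve $\{u^7-v^5=1\}\subset\CC^2$ under $(u,v)\mapsto(u^2,uv,v^2)$. Near infinity the curve is parametrized by $u=y^5$, $v=y^7(1-y^{-35})^{1/5}$. So $z=y^2$ and $\zeta=O(|y|^{-35})$, and $Z$ is asymptotic to $2C$ with rate $35/2>17$. A direct computation gives
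\[
Q=(6x_2\,\dif x_1-5x_1\,\dif x_2)(16x_2\,\dif x_1+17x_1\,\dif x_2).
\]
This does not vanish identically on $Z$, since neither $x_1^6/x_2^5=u^7/v^5$ nor $x_1^{16}x_2^{17}$ is constant there. By Lemma~\ref{lem: competitor}, $2\Sigma$ is not locally minimizing.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm: seshadri} assuming Theorem~\ref{thm: criterion}]
The first half of (i) is Theorem~\ref{thm: criterion}. If $\nu_k(P)>n$, take $Z\neq kC_P$ with rate $w>n$ and a component $Z'$ of $Z$ which is not a line of $C_P$. The function $x_1$ is unbounded on $Z'$. If $x_2/x_1$ were constant on $Z'$, all ends of $Z'$ would follow a single line of $C_P$. The linear equations of that line would tend to zero at infinity on $Z'$ and hence vanish on it, a contradiction. By \eqref{eq: Q n}, $Q$ does not vanish identically on $Z'$, and Lemma~\ref{lem: competitor} completes (i).

In view of (i) and Lemma~\ref{lem: calibration}, it remains to show that for every rational $0<w<1/\eps(P)$ there is $k$ with $\nu_k(P)\geq w$. Choose an irreducible curve $\Gamma$ with $\sum_p\mult_p\Gamma>w\deg\Gamma$, and let $\pi:S\to\Gamma$ be its normalization. Let $D$ be the divisor on $S$ whose coefficient at each point over $P$ is the vanishing order of $\zeta\circ\pi$. Then $\deg D=\sum_p\mult_p\Gamma$.

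For $l$ large and divisible, $\mathcal O(lD)\otimes\pi^*\mathcal O(-lw)$ has large degree, so it has a section with no zeros on $D$. Dividing the canonical section of $\mathcal O(lD)$ by it, we get a meromorphic section $F$ of $\pi^*\mathcal O(lw)$ whose divisor of zeros is $lD$. Regard $F$ as a function on the total space of $\pi^*\mathcal O(-1)$, homogeneous of degree $lw$ on the fibers. This space maps properly to $\CC^3$, and the image of the closure of $\{F=1\}$ is a holomorphic cycle not contained in $C_P$. It goes to infinity only over the points of $D$, where $|z|^{lw}|\zeta|^l$ is comparable to one. After adding suitable multiples of the lines of $C_P$, it is asymptotic to some $kC_P$ with rate $w$.
\end{proof}

\section{Minimizers for a family of cone metrics}\label{s: cone metrics}

To prove Theorem~\ref{thm: criterion} we must control the integral of the negative term in \eqref{eq: lower bound} by that of $|W|^2$. Fix an irrational number $w>\nu_k(C)$, let $r=\rho^w$, and consider on $M$ the metrics
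\[
g_t=r^2\left(w^2\,|\p\log\rho^2|^2+(1-t)\,w\,\gamma\right),\qquad0\leq t\leq\tfrac12.
\]
The metric $g_0=\ddb r^2$ is K\"ahler. We have $rw\Re\p\log\rho^2=\dif r$, while $\Im\p\log\rho^2$ and $\gamma$ are invariant and annihilate $V$. So each $g_t$ is a Riemannian cone with radial function $r$, whose dilations are the maps $x\mapsto\lambda\cdot x$ with $\lambda>0$. All the $g_t$ agree on the tangent planes of $C$.

A \emph{competitor} is a locally integral $2$-cycle $T$ in $M$ which, for some $R$, equals $kC$ on $\{r>R\}$ and has finite $g_0$-mass in $\{r\leq R\}$. We write $\mathcal A_t(T)$ for the $g_t$-mass of $T$ in $\{r\leq R\}$ minus that of $kC$; this does not depend on $R$. Unless stated otherwise, the measure $\|T\|$ and the unit tangent planes refer to $g_0$. For an oriented plane $\tau$ with $g_0$-orthonormal basis $(X,Y)$, let
\[
\ex(\tau)=1-\omega_{g_0}(X,Y)=2g_0(W).
\]
The form $\omega_{g_0}$ has a primitive of norm $O(r)$. We may therefore apply the Stokes theorem with a cutoff at the vertex, and obtain
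\begin{equation}\label{eq: excess}
\mathcal A_0(T)=\int\ex\,\dif\|T\|.
\end{equation}

\begin{prop}\label{prop: cone metric}
There is $t\in(0,\frac12]$ such that $\mathcal A_t(T)\geq0$ for every competitor $T$.
\end{prop}

\begin{proof}[Proof of Theorem~\ref{thm: criterion} assuming Proposition~\ref{prop: cone metric}]
Choose $w$ irrational with $\max\{\nu_k(C),a_3\}<w<b+a_1$. By \eqref{eq: algebra}, the $g_t$-area spanned by a $g_0$-orthonormal pair is at most
\[
\tfrac12\big(g_t(X)+g_t(Y)\big)\leq1-twr^2\omega_\gamma(X,Y).
\]
Proposition~\ref{prop: cone metric} and \eqref{eq: excess} thus give, for every competitor,
\begin{equation}\label{eq: coercivity}
tw\,T(r^2\omega_\gamma)\leq\int\ex\,\dif\|T\|.
\end{equation}

Let $R$ be small and let $T'$ be an integral current with the same boundary as $k\Sigma\res B_R$. Projecting onto $\overline{B_R}$, we may assume that $T'$ is supported there. Since $w>a_3$, homogeneity gives $g_0\leq\Lambda|\dif x|^2$ for $\rho\leq1$. Hence
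\[
T=kC+(\Phi^{-1})_\#(T'-k\Sigma\res B_R)
\]
restricts to a competitor in $M$.

We evaluate both sides of \eqref{eq: coercivity} using the $\hat g$-mass measure $\mu$ of $T$ on $\Phi^{-1}(\overline{B_R})$ and $\hat g$-orthonormal bases $(X,Y)$ of its tangent planes; elsewhere both integrands vanish. By \eqref{eq: algebra}, the $g_0$-area spanned by $(X,Y)$ exceeds $\omega_{g_0}(X,Y)$ by at most $2g_0(W)$. Therefore
\[
tw\int r^2\big(\gamma(U)-\gamma(W)\big)\,\dif\mu\leq2\int g_0(W)\,\dif\mu.
\]
As $wr^2\gamma\leq g_0\leq\Lambda|\dif x|^2$, it follows that $\int\rho^{2w}\gamma(U)\,\dif\mu\leq\Lambda\int|W|^2\,\dif\mu$, with $\Lambda$ independent of $R$ and $T'$. Let $\rho_R$ be the maximum of $\rho$ on $\Phi^{-1}(\overline{B_R})$. Then \eqref{eq: lower bound} yields
\[
\M(T')-\M(k\Sigma\res B_R)=\int\big(1-\Psi(X,Y)\big)\,\dif\mu\geq\left(1-\Lambda\rho_R^{2(b+a_1-w)}\right)\int|W|^2\,\dif\mu,
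\]
which is nonnegative if $R$ is small enough.
\end{proof}

We will prove Proposition~\ref{prop: cone metric} by contradiction, and we first collect the estimates satisfied by a minimizing counterexample. For an oriented plane $\tau$ at a point of $M$, let $\delta(\tau)$ be its distance to the set of oriented tangent planes of $C$, in a fixed dilation-invariant metric on the oriented Grassmann bundle of $M$. The form $\gamma$ is nonnegative and vanishes on the tangent planes of $C$, so
\begin{equation}\label{eq: integrands}
1-\Lambda t\,\delta(\tau)^2\leq|\tau|_{g_t}\leq1\qquad\text{when }|\tau|_{g_0}=1.
\end{equation}
In particular $C$, being minimal for $g_0$, is minimal for every $g_t$. Set $A_R=\{R\leq r<2R\}$ and $A_R'=\{R/2\leq r<4R\}$.

\begin{lem}\label{lem: estimates}
Suppose that $t>0$ is small and that $\mathcal A_t$ takes a negative value. Then there is a competitor $T\neq kC$ such that, for all $R>0$ and with $\Lambda$ independent of $t$,
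\begin{align}
\|T\|(\{r<R\})&\leq\Lambda R^2,\label{eq: mass}\\
\int_{A_R}\delta^2\,\dif\|T\|&\leq\Lambda\int_{A_R'}(d^2+\ex)\,\dif\|T\|,\label{eq: tilt}\\
\sup_{A_R\cap\spt T}d^2&\leq\Lambda R^{-2}\int_{A_R'}d^2\,\dif\|T\|,\label{eq: height}\\
\int\ex\,\dif\|T\|&\leq\Lambda t\int d^2\,\dif\|T\|.\label{eq: almost holomorphic}
\end{align}
\end{lem}

\begin{proof}
Minimize the $g_t$-mass among locally integral currents $S$ in $M$ with bounded support and the same boundary in $M$ as $kC\res\{r\leq1\}$. The radial retraction onto $\{r\leq1\}$ does not increase mass, so by the compactness theorem there is a minimizer $S$ supported in this set. Let $T=S+kC\res\{r>1\}$. Dilating a competitor on which $\mathcal A_t$ is negative, we see that $\mathcal A_t(T)<0$. In particular $T\neq kC$.

The mass of $S$ is bounded independently of $t$. The field $r\p_r$ has divergence two on every plane and can be cut off at the vertex, because $S$ has finite mass. So the monotonicity formula holds at the vertex, and \eqref{eq: mass} follows.

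In the next two paragraphs all metric notions refer to $g_t$, and $\Delta_\tau$ is the trace of the Hessian on $\tau$. Let $f$ be a smooth function on $M$, homogeneous of degree two in $r$, which equals $\frac12\operatorname{dist}(\cdot,C)^2$ near $C$ and is positive off $C$. We can choose it smoothly in $t$, so that it is uniformly comparable to $r^2d^2$. Let $x\in C$ with $r(x)=1$, and let $\xi$ be a small normal vector at $x$. At $\exp_x\xi$, identifying tangent spaces by parallel transport, the Jacobi equation gives
\[
\nabla^2f(X,X)=|X^\perp|^2-\big\langle\xi,\mathrm{II}(X^\top,X^\top)\big\rangle+O(|\xi|^2|X|^2).
\]
The second fundamental form $\mathrm{II}$ of $C$ is trace free. If $(X,Y)$ is an orthonormal basis of $\tau$ and $\alpha^2=|X^\perp|^2+|Y^\perp|^2$, we get $\Delta_\tau f\geq\alpha^2-\Lambda\alpha|\xi|-\Lambda|\xi|^2$. Moreover $\delta^2\leq\Lambda(\alpha^2+d^2+\ex)$, since $\ex\geq1$ on planes close to a tangent plane of $C$ with the wrong orientation. Hence
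\begin{equation}\label{eq: hessian}
\Delta_\tau f\geq-\Lambda d^2\qquad\text{and}\qquad\Delta_\tau f\geq c\,\delta^2-\Lambda(d^2+\ex).
\end{equation}
These bounds are trivial where $d$ is not small, so by homogeneity they hold on all of $M$. For $\phi\in C_c^\infty(M)$, the field $\phi\nabla f-f\nabla\phi$ vanishes on $C$. It is an admissible variation for $S$ and has zero tangential divergence on $C$, so
\begin{equation}\label{eq: green}
\int\phi\,\Delta_\tau f\,\dif\|T\|=\int f\,\Delta_\tau\phi\,\dif\|T\|.
\end{equation}
Taking for $\phi$ a cutoff function between $A_R$ and $A_R'$ gives \eqref{eq: tilt}.

For \eqref{eq: height} we may dilate so that $R=1$. Let $\varrho$ be the distance from a point $y\in A_1\cap\spt T\setminus C$, and let $\chi$ be a smooth nonincreasing function which equals one near zero and vanishes on $[1,\infty)$. For $s$ at most a small constant $s_0$, the function $\phi=\int_\varrho^\infty u\,\chi(u/s)\,\dif u$ satisfies
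\[
0\leq\phi\leq s^2\chi(\varrho/s),\qquad\Delta_\tau\phi\leq(\Lambda s^2-2)\,\chi(\varrho/s)+s\,\p_s\big[\chi(\varrho/s)\big].
\]
Let $I(s)=\int f\chi(\varrho/s)\,\dif\|T\|$. By \eqref{eq: hessian} and \eqref{eq: green}, $sI'-2I\geq-\Lambda s^2I$, so $e^{\Lambda s^2}s^{-2}I(s)$ is nondecreasing. As $S$ is minimizing near $y$, its density there is at least one. Letting $s\to0$ we find $f(y)\leq\Lambda I(s_0)$, which is \eqref{eq: height}.

Finally, $\mathcal A_t(T)<0$, \eqref{eq: excess} and \eqref{eq: integrands} give $\int\ex\,\dif\|T\|\leq\Lambda t\int\delta^2\,\dif\|T\|$. Summing \eqref{eq: tilt} over dyadic values of $R$ and absorbing the term with $\ex$ gives \eqref{eq: almost holomorphic} for small $t$.
\end{proof}

\section{Proof of the minimality for the cone metrics}\label{s: blowup}

\begin{proof}[Proof of Proposition~\ref{prop: cone metric}]
Since $w>\nu_k(C)$ is irrational, we can fix $\sigma\in(0,1)$ such that
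\begin{equation}\label{eq: sigma}
w(1-\sigma)>\nu_k(C)\qquad\text{and}\qquad\big[jw(1-\sigma),\,jw(1+\sigma)\big]\cap\Z=\emptyset\quad\text{for }1\leq j\leq k.
\end{equation}
Suppose that the proposition is false, and let $T_i$ be given by Lemma~\ref{lem: estimates} for a sequence $t_i\searrow0$.

\smallskip
\emph{Step 1: choice of a scale.} For fixed $i$ and $l\in\Z$, set
\[
h_l=\int_{A_{2^l}}d^2\,\dif\|T_i\|,\qquad\tilde h_l=h_l+t_i^{-1}\int_{A_{2^l}}\ex\,\dif\|T_i\|.
\]
The sum $\sum h_l$ is finite. It is positive, since by the constancy theorem a competitor supported on $C$ equals $kC$. By \eqref{eq: almost holomorphic},
\[
\sum_l\sum_{j\in\Z}4^{-\sigma|j|}\,\tilde h_{l+j}\leq\Lambda\sum_lh_l.
\]
Hence there is $l$ with $h_l>0$ and $\tilde h_{l+j}\leq\Lambda4^{\sigma|j|}h_l$ for all $j$. The conclusions of Lemma~\ref{lem: estimates} are invariant under dilations, so we may assume that $l=0$. Let $\eta_i>0$ be defined by
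\begin{equation}\label{eq: eta}
\eta_i^2=\int_{A_1}d^2\,\dif\|T_i\|.
\end{equation}
These numbers are bounded by \eqref{eq: mass}. By \eqref{eq: height} and \eqref{eq: tilt},
\begin{gather}
d\leq\Lambda\eta_i\,r^{-1}\max\{r,r^{-1}\}^{\sigma}\qquad\text{on }\spt T_i,\label{eq: two sided}\\
\int_K\ex\,\dif\|T_i\|\leq\Lambda_Kt_i\eta_i^2,\qquad\int_K\delta^2\,\dif\|T_i\|\leq\Lambda_K\eta_i^2\qquad\text{for compact }K\subset M.\label{eq: local bounds}
\end{gather}

\smallskip
\emph{Step 2: the limit current.} By \eqref{eq: mass}, a subsequence of $T_i$ converges to a locally integral cycle $Z$ in $M$. For $0\leq\chi\in C_c^\infty(M)$, \eqref{eq: local bounds} gives
\begin{equation}\label{eq: mass convergence}
\int\chi\,\dif\|Z\|\leq\lim_i\int\chi\,\dif\|T_i\|=\lim_iT_i(\chi\omega_{g_0})=Z(\chi\omega_{g_0}).
\end{equation}
So almost all tangent planes of $Z$ are positively oriented complex lines. By King's theorem \cite{King}, a locally integral cycle with this property is a sum of analytic curves with positive multiplicities. By the Remmert--Stein theorem, these curves extend across the origin.

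By \eqref{eq: two sided}, outside a fixed bounded set all the $T_i$ lie in the tubes and satisfy $|\zeta|\leq\Lambda|z|^{-w(1-\sigma)}$. By the constancy theorem, in each tube the pushforward of $T_i$ by $z$ has constant multiplicity outside a fixed disk. This multiplicity is $k$, because $T_i$ is a competitor. Both properties pass to the limit, so $Z$ is asymptotic to $kC$ with rate $w(1-\sigma)$. Now \eqref{eq: sigma} forces $Z=kC$. Applying \eqref{eq: mass convergence} to $d^2$ times a cutoff function, we conclude that $\eta_i\to0$.

\smallskip
\emph{Step 3: the power sums.} Fix one tube and a compact annulus $K\subset\CC^*$. For large $i$, the support of $T_i$ over $K$ lies in $\{|\zeta|\leq\Lambda_K\eta_i\}$. Its pushforward by $z$ has a constant integer multiplicity there, which is $k$ because $T_i\to kC$. So for almost every $z\in K$ the slice $T_{i,z}$ is a finite sum of points with signs, with $k+N_i(z)$ positive and $N_i(z)$ negative ones.

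The Jacobian $J=\frac{\sqrt{-1}}2\,\dif z\wedge\dif\bar z(\vec T_i)$ is bounded, and it is bounded below by a positive constant where $\delta$ is small. Hence $J\geq c_K-\Lambda_K\delta^2$ over $K$. By the area formula and \eqref{eq: local bounds},
\begin{equation}\label{eq: negative sheets}
\int_KN_i\leq\Lambda_K\int_{\{z\in K\}}\delta^2\,\dif\|T_i\|\longrightarrow0.
\end{equation}

For $\alpha=1,2$ and $1\leq j\leq k$, let $F=(\zeta_\alpha/\eta_i)^j$ and consider the power sums $u_i^{\alpha,j}(z)=T_{i,z}(F)$. They are bounded in $L^1(K)$. Since $T_i$ is a cycle, for every test function $\chi(z)$ supported in $K$,
\[
\int u_i^{\alpha,j}\,\dif\chi\wedge\dif z=T_i(F\,\dif\chi\wedge\dif z)=-T_i(\chi\,\dif F\wedge\dif z).
\]
The form $\dif F\wedge\dif z$ has type $(2,0)$ and norm at most $\Lambda_K/\eta_i$ on the support of $T_i$. By \eqref{eq: algebra}, its value on a unit plane is at most $\Lambda_K\eta_i^{-1}\sqrt{\ex}$. By Cauchy--Schwarz, \eqref{eq: mass} and \eqref{eq: local bounds}, the right-hand side is at most $\Lambda_K\sqrt{t_i}\,\sup|\chi|$ in absolute value.

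Thus $\bar\p u_i^{\alpha,j}\to0$ locally in the total variation norm on $\CC^*$. Convolution with the Cauchy kernel takes bounded sets of measures supported in a fixed compact set to precompact subsets of $L^1_{\mathrm{loc}}$. Applying this to $\bar\p(\chi u_i^{\alpha,j})$, we see that along a subsequence $u_i^{\alpha,j}$ converges in $L^1_{\mathrm{loc}}(\CC^*)$ to a holomorphic function $u^{\alpha,j}$. Using \eqref{eq: two sided} on the set $\{N_i=0\}$, together with \eqref{eq: negative sheets}, we obtain
\[
|u^{\alpha,j}(z)|\leq\Lambda|z|^{-jw}\max\{|z|,|z|^{-1}\}^{jw\sigma}.
\]
The coefficient of $z^{-l}$ in its Laurent series can therefore be nonzero only if $jw(1-\sigma)\leq l\leq jw(1+\sigma)$. By \eqref{eq: sigma}, all the $u^{\alpha,j}$ vanish.

\smallskip
\emph{Step 4: conclusion.} Let $v_i(z)$ be the sum of $|\zeta|^2/\eta_i^2$ over the points of $T_{i,z}$, counted without signs. Where $N_i=0$ there are exactly $k$ points, all positive, so $v_i\leq\Lambda_K$ and Newton's identities give
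\[
v_i\leq\Lambda\sum_{\alpha=1}^2\sum_{j=1}^k|u_i^{\alpha,j}|^{2/j}.
\]
The right-hand side tends to zero in measure. Where $N_i\geq1$, there are $k+2N_i\leq(k+2)N_i$ points, so $v_i\leq\Lambda_KN_i$. With \eqref{eq: negative sheets} we deduce that $\int_Kv_i\to0$.

Finally, we use the bound $1\leq\Lambda_K(|J|+\delta^2)$, the area formula, \eqref{eq: two sided} and \eqref{eq: local bounds} to get
\[
\eta_i^{-2}\int_{\{z\in K\}}d^2\,\dif\|T_i\|\leq\Lambda_K\int_Kv_i+\Lambda_K\int_{\{z\in K\}}\delta^2\,\dif\|T_i\|\longrightarrow0.
\]
For a suitable $K$ and all large $i$, the set $A_1\cap\spt T_i$ is contained in the parts of the finitely many tubes over $K$. This contradicts \eqref{eq: eta}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Chang} S.~X.-D. Chang. Two-dimensional area minimizing integral currents are classical minimal surfaces. \emph{J. Amer. Math. Soc.}, 1:699--778, 1988.

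\bibitem{DSS} C.~De Lellis, E.~Spadaro, and L.~Spolaor. Regularity theory for $2$-dimensional almost minimal currents III: Blowup. \emph{J. Differential Geom.}, 116:125--185, 2020.

\bibitem{Demailly} J.-P. Demailly. Singular Hermitian metrics on positive line bundles. In \emph{Complex algebraic varieties (Bayreuth, 1990)}, Lecture Notes in Math. 1507, pages 87--104. Springer, 1992.

\bibitem{EFM} N.~Edelen, L.~A. Franco Reyna, and P.~Minter. Entire area-minimizing surfaces in $\R^n$ of density two are quadratic or planar. arXiv:2606.15795, 2026.

\bibitem{Federer} H.~Federer. Real flat chains, cochains and variational problems. \emph{Indiana Univ. Math. J.}, 24:351--407, 1974.

\bibitem{GLO} F.~Gaia, X.~Li, and G.~Orriols. All stable Schoen--Wolfson cones are minimizing. arXiv:2611.27966, 2026.

\bibitem{HardtSimon} R.~Hardt and L.~Simon. Area minimizing hypersurfaces with isolated singularities. \emph{J. Reine Angew. Math.}, 362:102--129, 1985.

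\bibitem{King} J.~R. King. The currents defined by analytic varieties. \emph{Acta Math.}, 127:185--220, 1971.

\bibitem{LawlorMorgan} G.~Lawlor and F.~Morgan. Curvy slicing proves that triple junctions locally minimize area. \emph{J. Differential Geom.}, 44:514--528, 1996.

\bibitem{Lazarsfeld} R.~Lazarsfeld. \emph{Positivity in algebraic geometry I}. Springer, 2004.

\bibitem{Liu} Z.~Liu. Homologically area-minimizing surfaces that cannot be calibrated. arXiv:2310.19860, 2023.

\bibitem{McDuffPolterovich} D.~McDuff and L.~Polterovich. Symplectic packings and algebraic geometry. \emph{Invent. Math.}, 115:405--429, 1994.

\bibitem{MicallefWhite} M.~J. Micallef and B.~White. The structure of branch points in minimal surfaces and in pseudoholomorphic curves. \emph{Ann. of Math.}, 141:35--85, 1995.

\bibitem{MichaelSimon} J.~H. Michael and L.~Simon. Sobolev and mean-value inequalities on generalized submanifolds of $\R^n$. \emph{Comm. Pure Appl. Math.}, 26:361--379, 1973.

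\bibitem{Morgan82} F.~Morgan. On the singular structure of two-dimensional area minimizing surfaces in $\R^n$. \emph{Math. Ann.}, 261:101--110, 1982.

\bibitem{Morgan84} F.~Morgan. Area-minimizing currents bounded by higher multiples of curves. \emph{Rend. Circ. Mat. Palermo}, 33:37--46, 1984.

\bibitem{Nagata} M.~Nagata. On the $14$-th problem of Hilbert. \emph{Amer. J. Math.}, 81:766--772, 1959.

\bibitem{SchoenWolfson} R.~Schoen and J.~Wolfson. Minimizing area among Lagrangian surfaces: the mapping problem. \emph{J. Differential Geom.}, 58:1--86, 2001.

\bibitem{Simon} L.~Simon. \emph{Lectures on geometric measure theory}. Australian National University, 1983.

\bibitem{White84} B.~White. The least area bounded by multiples of a curve. \emph{Proc. Amer. Math. Soc.}, 90:230--232, 1984.

\bibitem{WhiteLectures} B.~White. Lectures on minimal surface theory. arXiv:1308.3325, 2013.

\bibitem{Young} L.~C. Young. Some extremal questions for simplicial complexes V. The relative area of a Klein bottle. \emph{Rend. Circ. Mat. Palermo}, 12:257--274, 1963.

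\bibitem{Zhang} Y.~Zhang. Cones over minimal products cannot be calibrated by smooth calibrations. arXiv:2604.16169, 2026.

\end{thebibliography}

\end{document}
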